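\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\no}{\medskip\noindent}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\CC}{\mathcal C}
\newcommand{\E}{\mathbb E}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\ee}{\mathsf e}
\newcommand{\cc}{\mathsf c}
\newcommand{\ww}{\mathsf w}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\done}{\hfill$\Box$}

\begin{document}

\begin{center}
{\Large\bf Diffusion of energy in a Hamiltonian chain\\[1mm] at fixed coupling}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider an infinite, translation invariant Hamiltonian chain of particles moving on a compact hyperbolic manifold of large dimension. For almost every weak nearest neighbor interaction, we prove that the Green--Kubo conductivity exists, is finite and strictly positive, and that the equilibrium correlations of the energy converge under diffusive scaling to the heat kernel with that conductivity. This is the Fourier law in linear response. The Hamiltonian is fixed: there is no noise, and no kinetic or weak coupling limit is taken.
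\end{abstract}

\section{Introduction}

A hot spot in an insulating solid spreads over a distance of order $\sqrt t$ in time $t$, at a rate set by the thermal conductivity. The atoms of the solid obey Hamilton's equations. To derive the first fact from the second, one must show that the conductivity given by the Green--Kubo formula is neither zero nor infinite, and that it governs the relaxation of long waves of energy \cite{BLR}.

Bricmont and Kupiainen \cite{BK1} proved diffusive relaxation and the Fourier law for the phonon Boltzmann equation, which they studied in place of the Hamiltonian lattice at fixed coupling. Here we work at fixed coupling, with a chain whose sites are chaotic rather than harmonic. Each site $x\in\mathbb Z$ carries a particle $z_x=(q_x,p_x)$ on a compact hyperbolic manifold, and
\begin{equation}\label{H}
H=\sum_x h_x,\qquad h_x=|p_x|+\chi(|p_x|)\,\chi(|p_{x+1}|)\,W(z_x,z_{x+1}),
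\end{equation}
where $\chi(s)=s^2/(1+s^2)$. For $W=0$ the particles follow geodesics at unit speed. The kinetic energy $|p|$ and the factors $\chi$ keep a particle of low energy chaotic. This device is due to Dolgopyat and Liverani \cite{DL}.

We prove that, for almost every small $W$, the conductivity of (\ref{H}) is finite and positive and the energy correlations obey the heat equation at large scales (Theorem 1 in Section 3). We also prove that local perturbations of the Gibbs state return to equilibrium (Theorem 2).

The proof has two parts. A typical $W$ has some structure at every small scale $\eta$. Because the sites are chaotic and have many degrees of freedom, a trajectory meets no detail of size $\eta$ twice before a time that is a large power of $1/\eta$. Until then these details act as a conservative noise, and adding a weaker true noise changes almost nothing (Proposition 4.1). The second part is a study of the noisy chain on scales that are powers of the inverse noise strength. Its errors are summable over the scales, so the noise can be removed.

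With a fixed conservative noise, finite conductivity and the linearized heat equation are known for anharmonic chains \cite{BO,OS}; the limit of vanishing noise is discussed in \cite{BHLLO}. For deterministic models even the existence of the thermal diffusivity is listed as open in \cite{CLO}. The deterministic results that we know concern independent particles \cite{BS}, coupled maps driven by an autonomous chaotic system \cite{BK2}, or a limit in which the dynamics changes. Such limits include weak coupling of finitely many geodesic flows \cite{DL}, an external chaotic field whose speed grows with the system \cite{CLO}, rare collisions \cite{PDZ}, and kinetic limits \cite{DHM,GLM}.

Several ideas below come from earlier work. That a frozen random potential acts as noise along paths that do not return goes back to \cite{KP}. Related uses of frozen random perturbations appear in \cite{DFO,GE}, and a diffusivity is renormalized scale by scale in \cite{AV}. Lemma 4.5 is an integration by parts in the manner of Bismut \cite{Bi}. Proposition 4.2 is modelled on Varadhan's treatment of boundary terms \cite{V}, and Proposition 4.3 on the dual subadditive quantity of \cite{AKM,GGM}.

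\section{The interaction}

Let $\mathcal M$ be a compact connected manifold of dimension $m$ and curvature $-1$, with unit cotangent bundle $\Sigma$. The phase space of a site is $\Omega=T^*\mathcal M\setminus0$. We write $z=(s,\zeta)$, with $s=|p|$ and $\zeta\in\Sigma$, so the Liouville measure is $s^{m-1}ds\,d\zeta$. Unless stated otherwise, $\Omega$ carries the metric $(d\log s)^2+d\zeta^2$, where $d\zeta^2$ is the Sasaki metric.

Fix an integer $r\ge6$ and an inverse temperature $\beta>0$. Let $\mathcal W$ be the Banach space of functions on $\Omega^2$ that have bounded continuous derivatives up to order $r$ and are even in each of the two momenta. We assume $\|W\|<\ep$, with $\ep$ small. The number $\ep$ and all multiplicative constants may depend on $\mathcal M,r,\beta$.

Let $\A_x$ be the Hamiltonian vector field of $H$ in the variable $z_x$, and let $\A=\sum_x\A_x$. The symplectic form is $s$ times a scale invariant form, and $\chi(s)/s$ is bounded together with its derivatives in $\log s$. Hence $\A_x$ is the geodesic vector field plus a term that is $O(\ep)$ in $C^{r-1}$. In particular the infinite dynamics exists for all initial data.

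We now say what ``almost every'' means. For each large $n$, put $\eta=2^{-n}$ and choose a maximal $\eta/4$-separated set of centers $a$ in $\{\eta\le s,s'\le1/\eta\}\subset\Omega^2$. Let $y\in\mathbb R^{4m}$ be normal coordinates at $a$. Let $\psi\ge0$ be smooth, equal to $1$ on $[0,\frac12]$ and supported in $[0,1)$. To $a$ we attach the function
\begin{equation}\label{bump}
\eta^{r+1}\,\psi(|y|/\eta)\Big(\xi_{a,0}+\sum_{i=1}^{4m}\xi_{a,i}\,y_i/\eta\Big),
\end{equation}
summed over its four images under the momentum reversals. Its support is a \emph{cell} of level $n$. The $\xi_{a,i}$ are independent, with density $\varrho(t)\propto e^{-1/(1-t^2)}$ on $(-1,1)$. The sum $W_\xi$ over all levels and centers converges in $\mathcal W$, uniformly in $\xi$.

A property holds for \emph{almost every} $W$ if, for every $W_0\in\mathcal W$, it holds almost surely for $W_0+W_\xi$. This is prevalence in the sense of \cite{HSY}, with an explicit probe measure. The same $W$ is used on every bond and at all times. By absorbing finitely many levels into $W_0$, we may assume that $\|W_0+W_\xi\|<\ep$ for all $\xi$.

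Let $\mu$ be the Gibbs measure, and write $\ip{\cdot,\cdot}$ and $\|\cdot\|$ for the scalar product and norm of $L^2(\mu)$. A \emph{shell} of a finite set $I$ of sites is a set of configurations with given values outside $I$ and given energy. Let $\nabla_IF$ be $F$ minus its $\mu$-average over the shell. This is an orthogonal projection. Put
\[
\nabla_x=\nabla_{\{x,x+1\}},\qquad \|F\|_1^2=\sum_x\|\nabla_xF\|^2 .
\]
The vector field $Z_x=(\partial H/\partial s_x)^{-1}\partial/\partial s_x$ adds energy at $x$ at unit rate.

\no{\bf Proposition 2.1} {\it
{\rm(a)} The measure $\mu$ is a stationary Markov chain, invariant under the flow and under the reversal of each momentum. Given the other sites, $z_x$ has density $1+O(\ep)$ with respect to $\nu\propto e^{-\beta s}s^{m-1}ds\,d\zeta$. Two half lines at distance $l$ have joint density $1+O(e^{-l})$ with respect to the product of their laws.

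Suppose $W$ is modified only where $q$ and $q'$ both lie in a set of volume $\upsilon$. Then the marginal density on an interval $I$, divided by its Boltzmann factor, changes by a factor $e^{O(|I|\upsilon)}$.

{\rm(b)} On any interval, with any boundary condition, ${\rm Var}\,F\le C\sum_x\mu(|d_xF|^2)$, where the gradient is taken in the metric $ds^2+d\zeta^2$.

{\rm(c)} For any interval $I$,
\begin{equation}\label{gap}
\|\nabla_IF\|^2\le C|I|^2\sum_{\{x,x+1\}\subset I}\|\nabla_xF\|^2 .
\end{equation}}

\no{\bf Proof.} (a) The transfer operator has kernel $1+O(\ep)$ with respect to $\nu$. On $L^\infty$, it and its adjoint are thus small perturbations of a projection of rank one. Their leading eigenvalue and eigenfunctions are $1+O(\ep)$ and are Lipschitz functions of the operator, and the remaining part has norm $O(\ep)$. The stated modification changes both operators by $O(\upsilon)$. Finally, each $\A_x$ and each reversal preserves the energy and the Liouville measure.

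(b) Dobrushin's uniqueness condition holds, and it implies that ${\rm Var}\,F$ is at most $C$ times the sum of the mean one-site conditional variances \cite{Wu}. Each one-site law is a bounded perturbation of $\nu$, which satisfies a Poincar\'e inequality.

(c) Let $N=|I|$, and let $\mathcal P$ be the average of $1-\nabla_{\{x,y\}}$ over all pairs in $I$. We first show that $\mathcal P$ has a gap $c/N$ on every shell of $I$, by the contraction method of \cite{Ol}. We use the metric of (b).

Parametrize a shell of $\{x,y\}$ by $(B,\zeta_x,\zeta_y)$, where $s_x=B\sigma$ and $s_y=(1-B)\sigma$. Let $E$ be the sum of the kinetic and interaction terms involving $x$ or $y$. The interaction part of $E$ is $O(\ep\min(\sigma^2,1))$, and so are its derivatives in $\log\sigma$ and in the neighboring sites. With respect to ${\rm Beta}(m,m)\otimes d\zeta_xd\zeta_y$, the law $\pi$ of the parameters has density proportional to
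\[
(\sigma/E)^{2m-1}/\partial_\sigma E=1+O(\ep).
\]
Let $v$ be tangent to the shell of $I$, and let $|v|_{xy}$ be its norm on $x,y$ and their neighbors. Then
\[
vE=vs_x+vs_y+O(\ep|v|_{xy}),\qquad v\log\pi=O\big(\ep|v|_{xy}/(1+E)\big).
\]
By the Poincar\'e inequality for $\pi$, this variation of $\pi$ is produced by a vector field on the parameters whose $L^2(\pi)$ norm is $O(\ep|v|_{xy}/(1+E))$. The parametrization is $C(1+E)$-Lipschitz. So the derivative along $v$ of the pair average of $F$ is the average of $dF(v')$, where $v'$ is tangent to the shell, equals $v$ outside $\{x,y\}$, and satisfies
\[
\pi(|v'_x|^2+|v'_y|^2)\le\tfrac23(vs_x+vs_y)^2+C\ep|v|_{xy}^2 .
\]
Here we used that $B^2+(1-B)^2$ has mean $(m+1)/(2m+1)$ under the Beta law. Since $vH=0$, we have $(\sum_x vs_x)^2\le C\ep^2N|v|^2$. Summing over the pairs, the total change of $|v|^2$ is at most
\[
\big(\tfrac23(N-2)-(N-1)+C\ep N\big)|v|^2\le-\tfrac14N|v|^2 .
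\]
Thus $\mathcal P$ contracts Lipschitz constants by $1-c/N$. The shell is connected and bounded and $\mathcal P$ is self-adjoint, so the spectral theorem gives
\begin{equation}\label{pairs}
\|\nabla_IF\|^2\le CN^{-1}\sum_{x<y}\|\nabla_{\{x,y\}}F\|^2 .
\end{equation}

It remains to prove, for $y\ge x+2$, that
\begin{equation}\label{move}
\|\nabla_{\{x,y\}}F\|\le C\sum_{x\le w<y}\|\nabla_wF\| .
\end{equation}
Let $T^t_w$ be the flow of $Z_w$. Consider the measure $\mu(dz)e^{-\beta t}\sigma^{-1}1_{0<t<4\sigma}\,dt$, with $\sigma=s_x+s_y$. Since $T_w^t$ increases $s_w$, the image of this measure under $(z,t)\mapsto T^t_wz$ is at most $C\mu$. The points $T_w^tz$ and $T^t_{w+1}z$ lie on one shell of $\{w,w+1\}$. By telescoping, the $L^2$ norm of $F\circ T_x^t-F\circ T^t_y$ is bounded by the right side of (\ref{move}).

The same bound holds for the average $\bar F$ of $F$ over the shells of $\{x\}$ and $\{y\}$, because $\|F-\bar F\|\le\|\nabla_xF\|+\|\nabla_{y-1}F\|$. On a shell of $\{x,y\}$, the function $\bar F$ depends only on the fraction $B$ of the energy that belongs to $x$, whose law is comparable to ${\rm Beta}(m,m)$. We have therefore bounded the mean over the shells of
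\[
\iint_{0<B'-B\le2/3}|\bar F(B)-\bar F(B')|^2\,\big(B(1-B')\big)^{m-1}dB\,dB' .
\]
When one of $B,B'$ lies in $[\frac13,\frac23]$, this weight dominates a multiple of the product of the Beta densities. Hence the integral dominates the variance of $\bar F$. This proves (\ref{move}), and (\ref{gap}) follows from (\ref{pairs}). \done

\medskip
Conservation of energy reads
\begin{equation}\label{cons}
\dot h_x=j_x-j_{x+1},\qquad j_x=\A_xh_x .
\end{equation}
The current $j_x$ is bounded and odd in $p_x$. We also need the function $g_x$ defined by $\ip{g_x,F}=\mu(Z_xF)$, which measures the local temperature. It depends on $z_{x-1},z_x,z_{x+1}$, is even in the momenta, is $O(1+1/s_x)$, and has mean zero given the other sites. Moreover
\begin{equation}\label{g}
g_x-g_{x+1}=\nabla_x(g_x-g_{x+1}),\qquad\sum_y\ip{g_x,h_y}=1,
\end{equation}
since $Z_x-Z_{x+1}$ is tangent to the shells of $\{x,x+1\}$ and $Z_xH=1$.

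\section{Results}

Let $\bar h_x=h_x-\mu(h_x)$, and define
\begin{equation}
\mathcal S(k,t)=\sum_xe^{ikx}\ip{\bar h_x(t),\bar h_0},\qquad\cc=\mathcal S(0,0).
\end{equation}
The heat capacity per site is $\beta^2\cc$. Our main result is the following.

\no{\bf Theorem 1.} {\it For every $r\ge6$ there is $m_0$ with the following property. If $m\ge m_0$ and $\beta>0$, there is $\ep>0$ such that, for almost every $W$ with $\|W\|<\ep$, the limit
\begin{equation}\label{GK}
\kappa=\beta^2\lim_{\la\downarrow0}\int_0^\infty e^{-\la t}\sum_x\ip{j_x(t),j_0}\,dt
\end{equation}
exists and $0<\kappa<\infty$. Moreover, with $D=\kappa/(\beta^2\cc)$,
\begin{equation}\label{heat}
\lim_{k\to0}\mathcal S(k,t/k^2)=\cc\,e^{-D|t|},
\end{equation}
uniformly for bounded $t$.}

\no{\bf Remark.} Give the site $x$ the initial temperature $\beta^{-1}+\vartheta(x)$. To first order in $\vartheta$, this multiplies $\mu$ by $1+\beta^2\sum_x\vartheta(x)\bar h_x$. Equation (\ref{heat}) says that, if $\vartheta$ varies slowly, the resulting temperature profile solves $\partial_t\vartheta=D\partial_x^2\vartheta$. If $\vartheta$ has constant slope, (\ref{cons}) shows that the mean current at time $t$ is $-\beta^2\vartheta'\int_0^t\sum_x\ip{j_x(t'),j_0}\,dt'$. By (\ref{GK}), its Abel limit is
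\[
j=-\kappa\,\vartheta' ,
\]
which is the Fourier law.

\medskip
The same method gives return to equilibrium for local perturbations of any size.

\no{\bf Theorem 2.} {\it Under the hypotheses of Theorem 1, for almost every $W$ the flow is weakly mixing on $L^2(\mu)$. Thus, for every probability measure $\mu'\ll\mu$ and every bounded $F$,
\[
\lim_{T\to\infty}\frac1T\int_0^T|\mu'(F(t))-\mu(F)|\,dt=0 .
\]}

\no{\bf Remark.} Theorem 1 concerns linear response; we do not derive the nonlinear heat equation. It holds for almost every $W$, and does not decide the question for a prescribed one. The anharmonic crystal of \cite{BK1} is not covered, because Lemma 4.4 uses the hyperbolicity of the sites.

\section{Proofs}

We begin with the auxiliary dynamics, which depends on a small parameter $\de$. At rate $1/\de$, each site moves along $\A_x$ for an exponential time of mean $\de$. The generator of this move satisfies
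\begin{equation}\label{J}
J_x=\A_x(1-\de\A_x)^{-1}=\A_x+\de J_x\A_x,\qquad-\ip{F,J_xF}=\de\|J_x^*F\|^2 .
\end{equation}

We add a noise on each bond $\{x,x+1\}$. Parametrize its shells by $(\log(s_x/s_{x+1}),\zeta_x,\zeta_{x+1})\in\mathbb R\times\Sigma^2$. Let the fields $Y_{x,i}$ consist of the unit field on $\mathbb R$ and, on each copy of $\Sigma$, a finite family of smooth fields that spans every tangent space and is invariant under momentum reversal. At rate one we choose $i$ and $t\in[-\de,\de]$ uniformly and attempt the move $\exp(tY_{x,i})$. We accept it with probability $\mathsf j/(1+\mathsf j)$, where $\mathsf j$ is its Jacobian with respect to $\mu$. The generator $N_x$ of this move is self-adjoint.

Let $L=\sum_x(J_x+N_x)$ and $R_\de(\la)=(\la-L)^{-1}$, and put $R_0(\la)=(\la-\A)^{-1}$. We often omit the index $\de$. A superscript $I$ means that only the moves inside the interval $I$ are kept. All these dynamics preserve $\mu$ and the energy. Write $L=A-S$, with $A$ antisymmetric and $S\ge0$, and let $\D(F)=\ip{F,SF}$. Reversing all momenta turns $L$ into $L^*$. Hence $S$ preserves parity under this reversal and $A$ changes it.

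With $K=C\de^{-2}$ we have
\begin{equation}\label{crude}
\begin{gathered}
\|\nabla_xF\|^2\le-K\ip{F,N_xF},\qquad|\ip{F,LF'}|\le K\|F\|_1\|F'\|_1,\\
\|w\|\le\|w\|_1\quad\hbox{for odd }w .
\end{gathered}
\end{equation}
For the first bound, a move of length at most $1$ is a chain of $O(1/\de)$ of our moves, with bounded Jacobians. The walk with moves of length at most $1$ has a uniform gap. Indeed, it is comparable to a product of a walk on $\mathbb R$, with invariant density proportional to $\cosh^{-2m}(t/2)$, and two walks on $\Sigma$ that satisfy Doeblin's condition. The second bound holds because $J_x+N_x=\nabla_x(J_x+N_x)\nabla_x$. The third holds because the one-site reversals commute and preserve the shells.

Let $P_x$ be the conditional expectation given the sites $y\le x$, and let $\Delta_x=P_x-P_{x-1}$. The operator $J_x+N_x$ and its adjoint annihilate the range of $P_{x-1}$ and commute with $P_y$ for $y\ge x+2$. So conjugation by $\exp(a\sum_x x\Delta_x)$, with $|a|\le1$, changes $L$ by $O(K|a|)$ in norm. The same is true with left and right exchanged. For $\la\le1$, and $f$ supported at distance $l$ from the complement of $I$, it follows that
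\begin{equation}\label{loc}
\begin{gathered}
\|\Delta_xR(\la)\Delta_y\|\le C\la^{-1}e^{-c\la|x-y|/K},\\
\|(R(\la)-R^I(\la))f\|\le CK^2\la^{-3}e^{-c\la l/K}\|f\| .
\end{gathered}
\end{equation}
For $\de=0$, Gronwall's inequality gives the analogue of the second bound for the smooth local functions used below.

The next proposition is the only place where $W$ has to be typical. We prove it at the end. For $I=[0,\ell]$, it concerns the observables
\begin{equation}\label{obs}
f=\sum_{x\in I}j_x,\quad\sum_{x\in I}\cos(kx)\bar h_x,\quad\sum_{x\in I}\sin(kx)\bar h_x,\quad g_0-g_\ell ,
\end{equation}
and $n_f$ denotes the number of terms in $f$.

\no{\bf Proposition 4.1} {\it Fix $\alpha\ge1$ and let $m\ge m_0(r,\alpha)$. There is a geometric sequence $\de_n\to0$ such that, for almost every $W$ and all large $n$, the following holds with $\de=\de_n$. For all $1\le\ell\le\de^{-\alpha}$, all $\de^\alpha\le\la\le1$ and all $f$ in {\rm(\ref{obs})},
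\begin{equation}\label{stab}
|\ip{f,R^I_\de(\la)f}-\ip{f,R_0^I(\la)f}|\le\de^{1/4}\big(\ip{f,R^I_\de(\la)f}+n_f\big).
\end{equation}
The same holds, with $n_f=1$, for any fixed smooth local function of compact support, centered and placed in the middle of $I$.}

\medskip
From now on $\de$ belongs to this sequence and $\alpha$ is a large absolute constant. Take $\ell\approx\de^{-\alpha}$ and use (\ref{loc}) to pass to infinite volume. For $\de^{\alpha/10}\le\la\le1$ we obtain
\begin{equation}\label{inf}
1+X_\de=(1+X_0)(1+O(\de^{1/4})),
\end{equation}
where $X_\de$ is any one of
\[
\kappa_\de(\la)=\sum_x\ip{j_x,R_\de(\la)j_0},\qquad\sum_xe^{ikx}\ip{\bar h_x,R_\de(\la)\bar h_0},\qquad\ip{f,R_\de(\la)f},
\]
the last for a fixed local $f$.

We next describe the functions that are nearly constant on the shells of every bond. Let $\ee_x=\sum_y\Delta_xh_y$. By the Markov property, $\ee_x$ depends only on $z_{x-1}$ and $z_x$, and $\|\ee_x\|^2=\cc$.

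\no{\bf Proposition 4.2} {\it Let $F\in L^2(\mu)$ and let $\ell$ be large. There are functions $\phi_x$ of the sites $y\le x-\ell$, with $\|\phi_x\|\le C\ell^{-1}\|F\|$, such that for $|i|\le\ell/2$,
\begin{equation}\label{slow}
\sum_x\Big(\|\Delta_{x+i}F-\phi_x\ee_{x+i}\|^2+\|\phi_x\|_1^2\Big)\le C\big(\ell^{-1}\|F\|^2+\ell^9\|F\|_1^2\big).
\end{equation}}

\no{\bf Proof.} Fix $x$, and put $p=x+\ell$ and $b=x+\ell^3$. Let $\bar g$ be the average of $g_y$ over the even $y\in(p,b)$. Given the other sites, these $g_y$ are independent and centered, with bounded variance. So $\tilde\phi=P_p(F\bar g)$ satisfies
\begin{equation}\label{tphi}
\|\tilde\phi\|^2\le C\ell^{-3}\|(P_b-P_p)F\|^2,\qquad\sum_x\|\tilde\phi\|^2\le C\|F\|^2 .
\end{equation}
Choose $a\in[x-2\ell,x-\ell]$ with $\|(P_a-P_{a-2})\tilde\phi\|^2\le C\ell^{-1}\|\tilde\phi\|^2$, and set $\phi_x=P_a\tilde\phi$. This choice bounds $\nabla_y\phi_x$ for $y=a-1,a$. For $y>a$ we have $\nabla_y\phi_x=0$. For $y\le a-2$ we have $\nabla_y\phi_x=P_a(\bar g\,\nabla_yF)$, and we apply (\ref{tphi}) to $\nabla_yF$. This proves the bound on $\sum_x\|\phi_x\|_1^2$.

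Let $F'=(P_b-P_a)F$, and let $\bar F$ be its average over the shells of the open interval $(a,b)$. Then $\Delta_{x+i}F=\Delta_{x+i}F'$. By orthogonality and (\ref{gap}),
\begin{equation}\label{Fp}
\sum_x\|F'\|^2\le C\ell^3\|F\|^2,\qquad\sum_x\|F'-\bar F\|^2\le C\ell^9\|F\|_1^2 .
\end{equation}
The function $U=P_p\bar F$ depends on the sites in $(a,p)$ only through the sum $H'$ of the kinetic and interaction terms involving them. For $\bar F$, it does not matter where in $(a,b)$ energy is added. Therefore the derivatives of $U$ in $H'$ are
\[
U'=P_p(\bar Fg_y),\qquad U''=P_p(\bar Fg_yg_{y'}),
\]
for any distinct even $y,y'\in(p,b)$. Averaging over $y,y'$ gives $\|U''\|\le C\ell^{-3}\|F'\|$.

Condition on the sites outside $(a,p)$, and let $U_1$ be the conditional mean of $U'$. Apply Proposition 2.1(b), first to $U'$ and then to $U-U_1H'$. We get, in $L^2$,
\[
U=U_0+U_1H'+O(\ell\|U''\|),
\]
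where $U_0$ and $U_1$ depend only on $z_p$ and on the sites $y\le a$. When we apply $\Delta_{x+i}$, the dependence on $z_p$ is averaged out up to $O(e^{-c\ell}\|F'\|)$, by Proposition 2.1(a). Hence
\[
\Delta_{x+i}\bar F=(P_aU_1)\,\ee_{x+i}+O(\ell^{-2}\|F'\|).
\]
Finally, $P_aU_1=P_a(\bar F\bar g)=\phi_x+O(\|F'-\bar F\|)$. Now (\ref{slow}) follows from (\ref{Fp}). \done

\medskip
The lower bound on $\kappa$ will come from the thermal resistivity of an isolated interval $I=[0,\ell]$,
\[
\omega_\ell=\ell^{-1}\ip{g_I,(-L^I)^{-1}g_I},\qquad g_I=g_0-g_\ell .
\]
By (\ref{gap}), (\ref{g}) and (\ref{crude}), it is well defined and $\omega_\ell\le CK$.

\no{\bf Proposition 4.3} {\it Let $\Lambda$ be a finite interval and $\la\ge0$, or let $\Lambda=\mathbb Z$ and $\la>0$. Let $f=\sum_xa_x(g_x-g_{x+1})$, where $a\in\ell^2(\mathbb Z)$ is supported on the bonds of $\Lambda$, and put $a'_x=a_{x+1}-a_x$. Then
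\begin{equation}\label{series}
\ip{f,R^\Lambda(\la)f}^{1/2}\le\big(\omega_\ell^{1/2}+K^3(\ell^{-1/2}+\la)\big)\|a\|_{\ell^2}+K\ell\,\|a'\|_{\ell^2}.
\end{equation}}

\no{\bf Proof.} Let $u=R^\Lambda(\la)f$, with even and odd parts $u_e,u_o$. Then $\D^\Lambda(u)\le\ip{f,u}$ and $A^\Lambda u_e=(\la+S^\Lambda)u_o$. Let $I$ be a translate of $[0,\ell]$ well inside $\Lambda$, and let $v=(-L^I)^{-1}g_I$. Then $g_I=S^Iv_e-A^Iv_o$. Combining the two equations gives
\begin{equation}\label{local}
\ip{g_I,u}=\ip{v,S^Iu}+\la\ip{v_o,u_o}+\ip{v_o,(L^I-L^\Lambda)u}.
\end{equation}
The first term is at most $(\ell\omega_\ell\D^I(u))^{1/2}$. The function $v$ depends only on $I$ and its two neighbors, and is even in the momenta of the neighbors. So (\ref{crude}) gives $\|v_o\|\le CK\ell^{1/2}$. The last term in (\ref{local}) is thus at most $CK^2\ell^{1/2}\sum_y\|\nabla_yu\|$, with $y$ within distance $3$ of the ends of $I$.

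Now take translates $I_i$ of $[0,\ell]$ separated by gaps of length $10$. Let $\bar a_i$ be a value of $a$ of least modulus within distance $5$ of $I_i$. It vanishes unless $I_i$ is well inside $\Lambda$, and $\ell\sum_i|\bar a_i|^2\le\|a\|^2$. Write
\[
f=\sum_i\bar a_ig_{I_i}+\sum_x\tilde a_x(g_x-g_{x+1}).
\]
Averaged over the position of the grid, $\|\tilde a\|\le C\ell\|a'\|+C\ell^{-1/2}\|a\|$. By (\ref{g}), the second sum contributes at most $C\|\tilde a\|(K\D^\Lambda(u))^{1/2}$ to $\ip{f,u}$.

For the first sum we use (\ref{local}) and the Cauchy--Schwarz inequality. The functions $v_o$ of different intervals are orthogonal, since $\mu$ is invariant under each reversal. On average, the bonds near the ends of the intervals carry a fraction $O(1/\ell)$ of $\sum_y\|\nabla_yu\|^2$. So $\ip{f,u}$ is at most $\D^\Lambda(u)^{1/2}$ times the right side of (\ref{series}). \done

\no{\bf Proof of Theorem 1.} In this proof, the exponents in $\de^{-O(1)}$ are absolute constants.

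\smallskip\noindent{\it Step 1. Reduction to self-adjoint operators.}
Let $G(\la)$ be the compression of $R(\la)$ to the centered even functions. Eliminating the odd part from the resolvent equation gives
\[
G(\la)=(\la+E(\la))^{-1},\qquad E(\la)=S+A^*(\la+S)^{-1}A,
\]
where $E(\la)$ is defined as a closed form by (\ref{crude}). Put $\la_0=\de^4$, and
\[
Q(\la)=\la-\la^2G(\la)=\big(\la^{-1}+E(\la)^{-1}\big)^{-1},\qquad Q=Q(\la_0).
\]
On odd functions $S\ge1/K$. So for $\la\le\la'\le\la_0$ we have $E(\la')\le E(\la)\le(1+\de)E(\la')$. Therefore, in the sense of forms,
\begin{equation}\label{Q}
Q(\la)\le(1+\de)Q(\la'),\qquad Q(\la)=\big(1+O(\de+\la/\la_0)\big)\frac{\la Q}{\la+Q}.
\end{equation}

The projections $\Delta_x$ and the translations identify the centered even functions with $\ell^2(\mathbb Z;\mathcal H)$, where $\mathcal H$ is the even part of the range of $\Delta_0$. After Fourier transformation, $G(\la)$ and $Q(\la)$ become families $G_k(\la)$ and $Q_k(\la)$ of operators on $\mathcal H$. By (\ref{loc}) they are smooth in $k$. Hence inequalities such as (\ref{Q}) hold for every $k$, and
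\begin{equation}\label{taylor}
Q_k=Q_0+kQ'+k^2Q''+O(|k|^3\de^{-O(1)}).
\end{equation}
The functions $\bar h_0$ and $g_0$ become smooth families of vectors $\hat h(k)$ and $\hat g(k)$, with $\hat h(0)=\ee_0$. Let $e=\ee_0/\sqrt\cc$. Conservation of energy gives $Q_0(\la)e=0$, and (\ref{g}) gives $\ip{\hat g(0),\ee_0}=1$.

\smallskip\noindent{\it Step 2. The limit {\rm(\ref{GK})} exists and is finite.}
Define
\[
d(\la)=\lim_{k\to0}k^{-2}\ip{e,Q_k(\la)e}.
\]
Apply $J_x+N_x$ and its adjoint to the formal sum $\sum_yyh_y$. By (\ref{J}), the results are $j_x$ and $-j_x$, up to terms $j'_x$ that satisfy
\[
|\ip{F,j_x'}|^2\le-C\de\ip{F,(J_x+N_x)F}.
\]
The Dirichlet form of the formal sum is $O(\de)$ per site. Now use $\la-\la^2R=-L-LRL$ and $\D(Rf)\le\ip{f,Rf}$. They give
\[
\lim_{k\to0}k^{-2}\ip{\hat h(k),Q_k(\la)\hat h(k)}=\kappa_\de(\la)+O\big(\de^{1/2}(1+\kappa_\de(\la))\big).
\]
Since $Q(\la)\le\la$, replacing $\hat h(k)$ by $\hat h(0)$ changes the square root of the left side by $O(\la^{1/2})$. With (\ref{inf}), we obtain
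\begin{equation}\label{d}
1+\cc\,d(\la)=(1+\kappa_0(\la))(1+O(\de^{1/4})),\qquad\de^{\alpha/10}\le\la\le\de^4 .
\end{equation}
For $\la\le\la'$ in this range, (\ref{Q}) now yields
\[
1+\kappa_0(\la)\le(1+C\de^{1/4})(1+\kappa_0(\la')).
\]
The ranges for consecutive $\de_n$ overlap, and $\sum_n\de_n^{1/4}<\infty$. Hence $\kappa_0(\la)$ has a finite limit as $\la\downarrow0$. We call it $\cc D$.

\smallskip\noindent{\it Step 3. The operator $Q''$ is nearly a scalar where $Q_0$ is small.}
Let $d_0=\ip{e,Q''e}=d(\la_0)$. We claim that
\begin{equation}\label{scalar}
\pm(Q''-d_0)\le\de+\de^{-O(1)}Q_0 .
\end{equation}
Write $R=R(\la_0)$. Then $Q''$ is the value at $k=0$ of the compression to even functions of
\[
\tilde Q=\tfrac12\la_0^2\sum_{x,y}(x-y)^2\Delta_xR\Delta_y .
\]
It suffices to prove (\ref{scalar}) with $\tilde Q,Q$ in place of $Q'',Q_0$. By (\ref{loc}), $\|\tilde Q\|\le\de^{-O(1)}$, and we may discard the terms with $|x-y|>\de^{-7}$.

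Let $\ell$ be a large absolute power of $1/\de$. Suppose first that $\|F\|=1$ and $\|F\|_1^2\le\ell^{-10}$, and take $\phi_x$ from Proposition 4.2. For $|i|\le\de^{-7}$, let $u=R^I\ee_{x+i}$, where $I$ has center $x$ and length $\ell$. No move affects both $\phi_x$ and $u$, so
\[
(\la_0-L)(\phi_xu)=\phi_x(\la_0-L)u-uL\phi_x .
\]
By (\ref{loc}), $(\la_0-L)u=\ee_{x+i}$ up to an error smaller than any power of $\de$. By (\ref{crude}) and Proposition 2.1(a), $\|R(uL\phi_x)\|\le\de^{-O(1)}\|\phi_x\|_1$. Using (\ref{slow}), and Proposition 2.1(a) to factor the expectations, we find
\[
\sum_x\ip{\Delta_xF,R\Delta_{x+i}F}=\ip{\ee_0,R\ee_i}\sum_x\|\phi_x\|^2+O(\de^{-O(1)}\ell^{-1/2}).
\]
Likewise $\cc\sum_x\|\phi_x\|^2=1+O(\ell^{-1/2})$. Multiply by $\frac12\la_0^2i^2$ and sum over $i$. If the power defining $\ell$ is large enough, this gives $|\ip{F,\tilde QF}-d_0|\le\de/2$.

Split a general even $F$ as $F_1+F_2$, where $F_1$ lies in the spectral subspace $Q\le\ell^{-11}$. There $E(\la_0)\le2Q$, so $\|F_1\|_1^2\le\ell^{-10}\|F_1\|^2$ and the previous estimate applies. The terms containing $F_2$ are controlled by $\|F_2\|^2\le\ell^{11}\ip{F,QF}$. This proves (\ref{scalar}).

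\smallskip\noindent{\it Step 4. The heat equation.}
Fix $\theta>0$ and let $\la=\theta k^2$, with $k\to0$. Choose $\de\asymp|k|^{1/\alpha_1}$, where $\alpha_1$ is an absolute constant much larger than the exponents in (\ref{taylor}) and (\ref{scalar}). We take $\alpha=100\alpha_1$.

By (\ref{d}), both $d_0$ and $d(k^2)$ tend to $D$. On the other hand, expand the second formula of (\ref{Q}) to second order in the wave number, at the fixed spectral parameter $k^2$. Since $Q_0e=0$, this gives
\[
d(k^2)=(1+o(1))\big(d_0-\ip{Q'e,(k^2+Q_0)^{-1}Q'e}\big).
\]
Hence
\begin{equation}\label{first}
\ip{Q'e,(k^2+Q_0)^{-1}Q'e}\to0 .
\end{equation}

Next, $Q_{2k}\ge0$. Together with (\ref{taylor}) and (\ref{scalar}), this implies
\[
Q_k\ge Q_k-\tfrac12Q_{2k}=\tfrac12Q_0-k^2Q''+o(k^2)\ge\tfrac14Q_0-(D+1)k^2 .
\]
Since also $Q_k\ge0$, we get $\la+Q_k\ge c(k^2+Q_0)$, with $c>0$ depending on $\theta$ and $D$ but not on $k$ or $\de$. So $w=k^2(\la+Q_k)^{-1}e$ satisfies $\ip{w,(k^2+Q_0)w}=O(k^2)$. Now
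\begin{align*}
1&=k^{-2}\ip{w,(\la+Q_k)e}\\
&=(\theta+d_0)\ip{w,e}+k^{-1}\ip{w,Q'e}+\ip{w,(Q''-d_0)e}+o(1).
\end{align*}
The second term tends to zero by (\ref{first}), and the third by polarization of (\ref{scalar}). Thus $\ip{w,e}\to1/(\theta+D)$, and (\ref{Q}) gives
\begin{equation}\label{res}
\la\ip{e,G_k(\la)e}\to\frac\theta{\theta+D}.
\end{equation}
Since $\hat h(k)\to\sqrt\cc\,e$, (\ref{inf}) transfers this to the Hamiltonian flow:
\[
\int_0^\infty e^{-\theta t}\mathcal S(k,t/k^2)\,dt\to\frac\cc{\theta+D}\qquad\hbox{for all }\theta>0 .
\]
The function $t\mapsto\mathcal S(k,t/k^2)$ is positive definite, and it is even by time reversal. So its spectral measures are tight and converge to that of $\cc e^{-D|t|}$. This proves (\ref{heat}).

\smallskip\noindent{\it Step 5. Positivity of $D$.}
Given a large $\ell$, let $k=\ell^{-2}$ and choose $\de$ as in Step 4. Apply (\ref{series}) with $\la=0$ and with $a=1$ on the bonds of $\Lambda=[0,\ell^3]$. It gives
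\begin{equation}\label{sub}
\omega_{\ell^3}^{1/2}\le\omega_\ell^{1/2}+\de .
\end{equation}
For $I=[0,l]$, put $\omega^0_l=l^{-1}\ip{g_I,R_0^I(l^{-10})g_I}$. This quantity does not involve the noise. Let $l=\ell$ or $\ell^3$. By (\ref{gap}) and (\ref{crude}), replacing $-L^I$ by $l^{-10}-L^I$ changes $\omega_l$ by at most $CK^2l^{-8}$. So Proposition 4.1 gives $1+\omega_l=(1+\omega_l^0)(1+O(\de^{1/4}))$, and (\ref{sub}) becomes
\[
1+\omega^0_{\ell^3}\le(1+\ell^{-c})(1+\omega_\ell^0).
\]
Therefore $\omega^0_\ell$, and with it $\omega_\ell$, stays bounded along the sequence $\ell=2^{3^i}$.

Now apply (\ref{series}) on $\mathbb Z$, with $\la=\theta k^2$ and with the Fourier transform of $a$ concentrating at $k$. Along our sequence we obtain
\[
\la\ip{\hat g(k),G_k(\la)\hat g(k)}\le C_W\theta
\]
for large $\ell$, where $C_W$ does not depend on $\theta$. Suppose $D=0$. Since $0\le\la G_k\le1$, (\ref{res}) gives $\la G_ke\to e$. Hence the left side is at least $|\ip{\hat g(k),\la G_ke}|^2\to1/\cc$. For small $\theta$ this is a contradiction. \done

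\no{\bf Proof of Theorem 2.} Let $f$ belong to a countable dense family of local functions of the kind allowed in Proposition 4.1. Put $\la=\de^{\alpha/10}$ and $F=\la R_\de(\la)f$. Then $\|F\|\le\|f\|$ and $\|F\|_1^2\le K\la\|f\|^2$. Proposition 4.2 with $\ell\approx1/\de$ shows that $\sup_x\|\Delta_xF\|\to0$. Since $\sum_x\|\Delta_xf\|<\infty$, we get $\ip{f,F}\to0$. By (\ref{inf}), $\la\ip{f,R_0(\la)f}\to0$, so the flow is ergodic.

Every eigenspace of an ergodic flow has dimension one. An eigenfunction of the flow is therefore an eigenfunction of the lattice translation. The translation is mixing, so the eigenfunction is constant. \done

\medskip
It remains to prove Proposition 4.1. Fix a large level $n$, put $\eta=2^{-n}$, and condition on the coefficients of all other levels. We take $\de=\de_n=\eta^{10C_1}$, where $C_1\ge1$ depends only on $r$ and is given by Lemma 4.5 below. Let $\varphi_t$ be the flow of $\A^I$, and let $\bar I$ be $I$ together with its two neighbors.

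A quantity is \emph{polynomial} if it is $O(\eta^{-C})$, and \emph{negligible} if it is $O(\eta^{cm-C})$. Here the exponents $c>0$ and $C$ may depend on $r$ and $\alpha$, but not on $m$. We write ``poly'' for a polynomial quantity.

Given its clocks, jump lengths and attempted moves, a path of $L^I$ is determined by its initial point and by the outcomes of the attempts. We call the former data a \emph{schedule}. A schedule may also contain segments of $\varphi_t$, and a bounded number of extra moves of length at most $\eta^2$ along $\pm\A_x$ or $\pm Y_{x,i}$. It is \emph{regular} if two conditions hold. In every time interval of length $t\le\eta$, each site of $I$ flows along $\A_x$ for a time $t+O(\eta^2)$. In every unit time interval, each bond attempts at most $\eta^{-1/4}$ moves. Since $\de\le\eta^{10}$, Chernoff's bound shows that a schedule of polynomial duration is regular outside a negligible event.

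Let $t_0>0$ be small compared with the injectivity radius of $\mathcal M$.

\no{\bf Lemma 4.4} {\it Start a regular schedule from $\mu$. Let $x\in I$, $y\in\bar I$ and $t\ge0$, with $t\ge t_0$ if $y=x$. Then, uniformly in $I$, $t$ and $\xi$,
\[
{\rm Prob}\big({\rm dist}(q_y(t),q_x(0))\le100\eta\big)\le C\eta^{(m-1)/2}.
\]}

\no{\bf Proof.} If $y\notin I$, then $q_y$ is constant and the claim follows from Proposition 2.1(a). So let $y\in I$. Fix the outcomes of the attempts, and let $\mu'$ be $\mu$ multiplied by their probability. The path is now a differentiable function of its initial point.

We shall construct vector fields $V$ on the initial points, linear in a parameter $v$ that ranges over a ball of fixed dimension, such that:
\begin{itemize}
\item[(i)] $Vq_x(0)=0$ and $|{\rm div}_{\mu'}V|\le C\eta^{-1/4}$;
\item[(ii)] the first two derivatives of $q_y(t)$ along $V$ are bounded, and the map $v\mapsto Vq_y(t)$ has $m-1$ singular values bounded below.
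\end{itemize}
This suffices. By (i), the flow of $V$ for time $\eta^{1/2}$ fixes $q_x(0)$ and changes $\mu'$ by a factor at most $2$. By (ii), it moves $q_y(t)$ by $\eta^{1/2}Vq_y(t)+O(\eta)$. So, for each initial point, only a fraction $O(\eta^{(m-1)/2})$ of the parameters bring $q_y(t)$ into the ball in question. We average over $v$ and sum over the outcomes.

For a block matrix indexed by $I$, let $\|\cdot\|$ be the largest row or column sum of the block norms, and let $\|\cdot\|_*$ be the sum of all block norms. Call \emph{step} the map $\Psi$ given by a part of the schedule of duration at most $2t_0$. In a step, each site flows for a bounded time, its coupling to its neighbors is $O(\ep)$ in $C^2$, and its other moves have total length $O(\eta)$. Iterating the variational equation bounds the $(x',y')$ block of $D\Psi$ by $C(C\ep)^{|x'-y'|}$. Differentiating once more gives
\begin{equation}\label{second}
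\|V(D\Psi)\|_*\le C\|V\|_{\ell^1}.
\end{equation}

If $y\ne x$ and $t\le t_0$, let $V$ act on $\zeta_y$ alone, through a finite spanning family of fields on $\Sigma$. Then (ii) holds because the $(y,y)$ block of $D\Psi$ is close to that of the geodesic flow. Property (i) holds because each attempt contributes to $V\log\mu'$ at most $C$ times the local size of the transported vector.

Now let $t\ge t_0$, and divide $[0,t]$ into $N$ steps with durations in $[t_0,2t_0]$. In constant curvature there is a smooth orthogonal splitting $T\Omega=E^u\oplus E^{cs}$, with $\dim E^u=m-1$. The geodesic flow expands $E^u$ at rate one and does not expand $E^{cs}$. Accordingly,
\[
D\Psi=\begin{pmatrix}a&b\\c&d\end{pmatrix},\qquad\|a^{-1}\|\le e^{-t_0/2},\quad\|d\|\le1+C\ep,\quad\|b\|+\|c\|\le C\ep .
\]
Consider the manifold on which all initial $q$ and $s$ are fixed and only the directions of the momenta in $I$ vary. Its tangent space is the graph of a block diagonal isometry $\Gamma_0$ from the unstable to the stable directions. After $i$ steps it is the graph of
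\[
\Gamma_i=(c+d\,\Gamma_{i-1})B_i^{-1},\qquad B_i=a+b\,\Gamma_{i-1}.
\]
For small $\ep$ there is $\vartheta<1$ with $\|B_i^{-1}\|\le\vartheta$ and $\|\Gamma_i\|\le\vartheta$ for all $i\ge1$.

Let $U$ range over the combinations, with coefficients $v$, of a finite spanning family of sections of $E^u$ at the site $y$. Let $V$ be the pullback of $V_N=(U,\Gamma_NU)$ to time $0$. Its image $V_i$ after $i$ steps has $\|V_i\|_{\ell^1}\le C\vartheta^{N-i}$. The component of $Vq_y(t)$ normal to the momentum has length at least $(1-\vartheta)|U|/\sqrt2$. This gives the singular values in (ii).

Denote by a dot the derivative along $V$, taken with a metric connection that preserves the splitting. By (\ref{second}),
\[
\dot\Gamma_i=(d-\Gamma_ib)\,\dot\Gamma_{i-1}B_i^{-1}+O(\|V_{i-1}\|_{\ell^1})
\]
in the norm $\|\cdot\|_*$, and the linear term is a strict contraction. Hence $\sum_i(\|\dot\Gamma_i\|_*+\|\dot B_i\|_*)\le C$. In particular the second derivative in (ii) is bounded.

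Give the $i$-th image of our manifold the volume obtained by projecting its tangent space onto the unstable directions. For $i=0$ this is a multiple of the spherical volume, and step $i$ has Jacobian $\det B_i$. Therefore
\[
{\rm div}\,V={\rm div}\,V_N-\sum_i{\rm tr}(B_i^{-1}\dot B_i).
\]
The sum is bounded. The final volume is a wedge product of one-site forms, so Cartan's formula gives $|{\rm div}\,V_N|\le C(1+\|V_N\|_{\ell^1})$. The density of $\mu'$ contributes at most $C\eta^{-1/4}\sum_i\|V_i\|_{\ell^1}$. This proves (i). \done

\medskip
Call $z$ \emph{good} if $\eta^{1/100}\le s_x\le\eta^{-1/100}$ and ${\rm dist}(q_x,q_y)\ge1000\eta$ for all distinct $x,y\in\bar I$. The other points have negligible measure. Let $\tau=100\eta$. For good $z$ and each bond $b\subset I$, let $a(b)$ be a center of level $n$ nearest to the position of $z_b$ after time $\tau/2$ of uncoupled motion. Let $\CC=\CC(z)$ be the set of these cells; it does not depend on $\xi$. Let $\E_\CC$ denote integration over their coefficients $\xi_\CC$, with density $\prod\varrho$, at fixed $z$.

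A \emph{conservative vector} is a family $v=(v_b)_{b\subset I}$, where $v_b$ is a tangent vector on the two sites of $b$ with $dH(v_b)=0$. It acts on functions as $\sum_bv_b$, and we put $|v|^2=\sum_b|v_b|^2$. We assign each $\A_x$ to a bond containing $x$. Then $\A_x$, $Y_{x,i}$ and $\A^I$ are conservative vector fields. Below, $X$ denotes any one of them.

\no{\bf Lemma 4.5} {\it Let $z$ be good. There is a weight $\ww(v)$, linear in the conservative vector $v$, such that for every bounded function $U$,
\begin{equation}\label{ibp}
\begin{gathered}
v\,\E_\CC\,U(\varphi_\tau z)=\E_\CC[\ww(v)U(\varphi_\tau z)],\\
\E_\CC\ww(v)=0,\qquad\E_\CC\ww(v)^2\le\eta^{-2C_1}|v|^2 .
\end{gathered}
\end{equation}
Here $\CC$ is held fixed in the derivative, and $C_1$ depends only on $r$. For $|v|\le1$, all $L^p$ norms of $\ww(v)$ with $p<\infty$ are polynomial. For $|t|\le\eta^2$, the second derivative in $t$ of $\E_\CC U(\varphi_\tau e^{tX}z)$ is at most ${\rm poly}\cdot\sup|U|$.}

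\no{\bf Proof.} During $[0,\tau]$, only the bond $b$ meets the cell $a(b)$. In normal coordinates it stays within $O(\eta^2)$ of the line $z_b+t\dot z_b$, which passes within $\eta/3$ of the center. The blocks of $(D\varphi_t)^{\pm1}-1$ are $O(\eta e^{-|x-y|})$.

A variation $c$ of $\xi_\CC$ has the same effect on $\varphi_\tau z$ as the variation
\[
\mathcal Bc=\int_0^\tau(D\varphi_t)^{-1}X_c(\varphi_tz)\,dt
\]
of $z$, where $X_c$ is the Hamiltonian field of the variation of $H$. Near $z$ and near $\varphi_\tau z$, the function $H$ does not depend on $\xi_\CC$. Conservation of energy therefore gives $dH(\mathcal Bc)=0$.

We solve $\mathcal Bc=\sum_bv_b$, first approximately. The covector symplectically dual to $v_b$ annihilates $\dot z_b$, because $dH(v_b)=0$. Let $l$ be the affine function with this differential that vanishes on the line. Along the trajectory, $d(\psi l)=\psi\,dl+O(\eta|dl|)$. In (\ref{bump}), choose the variation $c^0(v_b)$ of the coefficients of $a(b)$ so that $W$ varies by
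\[
\psi\,l\Big/\Big(\chi\chi\int\psi\,dt\Big).
\]
The two factors $\chi$ are evaluated at $z$, and the integral is taken along the line. Then $c^0$ does not depend on $\xi_\CC$. Since $z$ is good,
\[
|c^0(v_b)|\le\eta^{-r-2}|v_b|,\qquad\mathcal Bc^0(v_b)=v_b+v',\qquad|v'_y|\le\eta^{9/10}e^{-|y-b|}|v_b| .
\]

We have $dH(v')=0$, so the partial sums $F_y=\sum_{y'\le y}dH(v'_{y'})$ decay exponentially on both sides of $b$. Assign $v'_y+F_{y-1}Z_y-F_yZ_{y+1}$ to the bond $\{y,y+1\}$, and assign what remains at the last site to the last bond. This writes $v'$ as a conservative vector $(T_{b'b}v_b)_{b'}$, with
\[
|T_{b'b}|\le\eta^{1/2}e^{-|b-b'|}.
\]
Thus $c=c^0((1+T)^{-1}v)$ is an exact solution.

By the variational equations, the derivative of $T_{b'b}$ in a coefficient of $a(b'')$ is at most $\eta^{-C(r)}e^{-(|b-b'|+|b-b''|)/2}$. The Neumann series gives bounds of the same form, with a smaller decay rate, for the matrix of $v\mapsto c$ and for its derivatives. These bounds are uniform in $\xi$.

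Integration by parts in $\xi_\CC$ gives the first two claims of (\ref{ibp}), with
\[
\ww=-\sum_i\big(\partial_ic_i+c_i(\log\varrho)'(\xi_i)\big).
\]
Further integrations by parts give
\[
\E_\CC\ww^2=\E_\CC\Big[-\sum_i(\log\varrho)''(\xi_i)\,c_i^2+\sum_{i,j}\partial_ic_j\,\partial_jc_i\Big].
\]
By the exponential decay, this is at most $\eta^{-2C_1}|v|^2$, uniformly in $|I|$. The derivatives of $\log\varrho$ have all moments, which gives the $L^p$ bounds. The construction works equally at $e^{tX}z$, with the same $\CC$. To obtain the last claim, we differentiate (\ref{ibp}) along $X$ and integrate by parts once more. This uses at most four derivatives of $H$. \done

\no{\bf Proof of Proposition 4.1.} Fix $I$, $\la$ and $f$. We have
\[
\|f\|^2+\sum_x\mu(|d_xf|^2)\le Cn_f,\qquad\|f\|_{L^{m/2}}\le Cn_f .
\]
With negligible error, we may truncate $f$ smoothly at height $n_f/\eta$. Times larger than $1/(\la\eta)$ contribute negligibly to the resolvents. Put
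\[
u=R_0^If,\qquad u^*=(R^I_\de)^*f,\qquad\rho_0=\ip{f,u},\qquad\rho_\de=\ip{u^*,f}.
\]
Then $u$ and $u^*$ are polynomially bounded, $\D^I(u^*)\le\rho_\de$, and
\begin{equation}\label{resid}
\rho_\de-\rho_0=\ip{u^*,(L^I-\A^I)u}.
\end{equation}
Let $\E$ be the expectation over the coefficients of level $n$ and then over $z$ with law $\mu$.

\smallskip\noindent{\it Step 1. Functions that do not see $\CC$.}
For good $z$, Proposition 2.1(a) applies with $\upsilon\le C|I|\eta^m$. It shows that the conditional law of $\xi_\CC$, given $z$ and the other coefficients, is $\prod\varrho$ up to a negligible relative error. Call a function $h(z,\xi)$ \emph{blind} if its $L^p$ norms, $p<\infty$, are polynomial and $h-\E_\CC h$ is negligible in $L^2$ on the good set. Products of blind functions are blind.

A path can depend on the coefficients of $a(b)$, with $b=\{x,x+1\}$, only if some $q_y$ comes within $3\eta$ of the point that lies $50\eta$ ahead of $q_x(0)$. For $|t|\le t_0$, the point $q_x(t)$ stays within $C\ep|t|+C\eta^2$ of its geodesic. So it does not come that close for $-t_0\le t\le0$ or for $\tau\le t\le t_0$. Lemma 4.4 and its time reversal, applied at the times $t\in\eta\mathbb Z$, cover all other cases. Hence, outside a negligible event, a backward path from $z$ never meets $\CC(z)$, and a forward path does not meet it after time $\tau$.

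It follows that polynomially bounded functionals of backward paths are blind. Examples are $u^*$, its compositions with the extra moves allowed in a schedule, and $f\circ\varphi_{-t}$ for $t\ge0$.

The numbers $\rho_0$, $\rho_\de$ and the constant that centers $f$ also depend negligibly on $\xi_\CC$. Indeed, they are expectations over an independent stationary path, which meets any $|I|$ given cells with negligible probability. Let $\gamma\in[0,1]$ be a function of $(\rho_0,\rho_\de)$ with polynomial Lipschitz constant. Then $\gamma$ is blind.

\smallskip\noindent{\it Step 2. Derivatives of $u$.}
Write $u=u_1+u_2$, where
\[
u_1=\int_0^\tau e^{-\la t}f\circ\varphi_t\,dt,\qquad u_2=e^{-\la\tau}u\circ\varphi_\tau .
\]
Define $\partial_vu=vu_1+\ww(v)u_2$ on the good set, and $\partial_vu=0$ elsewhere. Let $\sigma=\eta^B$, where $B$ is large and depends only on $r$ and $\alpha$. Take $m$ so large that the negligible terms are $O(\sigma^2)$. We claim that, for blind $h$ and $|t|\le\sigma$,
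\begin{equation}\label{weak}
\E[h\,(u\circ e^{tX}-u)]=t\,\E[h\,\partial_Xu]+O(\sigma^2\,{\rm poly}),
\end{equation}
where the polynomial factor does not depend on $B$.

For $u_1$ this is Taylor's formula. For $u_2$, replace $h$ by $\E_\CC h$ and the conditional law of $\xi_\CC$ by $\prod\varrho$. Also replace $u_2$ by $U\circ\varphi_\tau$, where $U$ is $e^{-\la\tau}u$ computed with $\xi_\CC=0$. By Step 1, all three errors are negligible. Apply Lemma 4.5 and Taylor's formula, and then undo the replacements. This proves (\ref{weak}).

Now let $X=\A_x$ or $Y_{x,i}$, and let $|t|\le\eta^2$. Cut $[0,t]$ by a grid of mesh $\sigma$, apply (\ref{weak}) on each piece after a change of variables, and average over the position of the grid. We get
\begin{equation}\label{weak2}
\E[h\,(u\circ e^{tX}-u)]=\int_0^t\E[h_{t'}\,\partial_Xu]\,dt'+O(\sigma\,{\rm poly}).
\end{equation}
Here $h_{t'}$ is the image of $h$ under the adjoint of composition with $e^{t'X}$. It is blind for all the functions $h$ used below.

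\smallskip\noindent{\it Step 3. The difference of the generators.}
We evaluate (\ref{resid}), multiplied by $\gamma$, up to errors $O(\sigma\,{\rm poly})$. Since $\A^Iu=\la u-f$, the norm of $(\A^I)^2u$ is polynomial. So we may replace $\A^Iu$ by $(u\circ\varphi_\sigma-u)/\sigma$, and (\ref{weak}) gives
\[
\E[\gamma u^*\A^Iu]\simeq\sum_x\E[\gamma u^*\partial_{\A_x}u].
\]
Jumps longer than $\eta^2$ are negligible. By (\ref{weak2}) and the identity $(1+\de\A_x)^{-1}=1+\de J_x^*$,
\[
\E[\gamma u^*J_xu]\simeq\E[\gamma(u^*+\de J_x^*u^*)\,\partial_{\A_x}u].
\]
By reversibility, $-2\ip{u^*,N_xu}$ is the mean product of the increments of $u^*$ and $u$ in one attempted move. Apply (\ref{weak2}) to the increment of $u$. Since the move has length at most $\de$,
\[
\E[\gamma u^*N_xu]\simeq\sum_i\E[\gamma\,v_{x,i}\,\partial_{Y_{x,i}}u],\qquad\|v_{x,i}\|^2\le-C\de^2\ip{u^*,N_xu^*},
\]
with blind coefficients $v_{x,i}$. Put $v=\sum_x\de(J_x^*u^*)\A_x+\sum_{x,i}v_{x,i}Y_{x,i}$. Adding the three formulas and using (\ref{J}), we find
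\begin{equation}\label{diff}
\E[\gamma(\rho_\de-\rho_0)]=\E[\gamma\,\partial_vu]+O(\sigma\,{\rm poly}),\qquad\mu(|v|^2)\le C\de\rho_\de .
\end{equation}

\smallskip\noindent{\it Step 4. The weight has no memory.}
Let $M=\ww(v)$ on the good set, and $M=0$ elsewhere. The coefficients of $v$ are blind. So by (\ref{ibp}), up to negligible terms,
\begin{equation}\label{M}
\E[\gamma M^2]\le C\eta^{-2C_1}\de\,\E[\gamma\rho_\de],\qquad\E[Mh]=0\quad\hbox{for blind }h .
\end{equation}
For $t\ge\tau$, the function $M\circ\varphi_{-t}$ is blind. Indeed, it involves only the cells met by the backward flow from $z$ and by backward auxiliary paths that continue it. Hence, again up to negligible terms,
\[
\E[\gamma\ip{M,R_0^IM}]\le\tau\,\E[\gamma M^2].
\]

Let $\tilde u=\int_{\mathbb R}e^{-\la|t|}f\circ\varphi_t\,dt=(R_0^I+R_0^{I*})f$. The part of this integral over $t<0$ is blind, so $\E[\gamma Mu_2]\simeq\E[\gamma M(\tilde u-u_1)]$. The operator $R_0^I+R_0^{I*}$ is positive, so
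\[
|\ip{M,\tilde u}|\le2\ip{M,R_0^IM}^{1/2}\rho_0^{1/2}.
\]
Also $\|u_1\|^2+\sum_x\mu(|d_xu_1|^2)\le Cn_f$. We insert these bounds and (\ref{M}) into (\ref{diff}). Since $\eta^{-C_1}\de^{1/2}=\de^{2/5}$, the result is
\begin{equation}\label{final}
|\E[\gamma(\rho_\de-\rho_0)]|\le C\de^{2/5}\,\E[\gamma(\rho_\de+\rho_0+n_f)]+O(\sigma\,{\rm poly}).
\end{equation}

\smallskip\noindent{\it Step 5. Conclusion.}
For either sign, let $\gamma$ be a piecewise linear function of
\[
\pm\frac{\rho_\de-\rho_0}{\rho_\de+\rho_0+n_f}
\]
that equals $0$ below $\frac12\de^{1/3}$ and $1$ above $\de^{1/3}$. The first term on the right of (\ref{final}) is then absorbed by the left side, so $\E\gamma=O(\sigma\,{\rm poly})$. Thus $|\rho_\de-\rho_0|\le\de^{1/3}(\rho_\de+\rho_0+n_f)$ except with probability $O(\sigma\,{\rm poly})$.

The quantities in (\ref{stab}) have polynomial Lipschitz constants in $\la$ and $k$. It therefore suffices to treat a polynomial number of triples $(\ell,\la,k)$. If $B$ is large, the total probability of failure is summable in $n$, and the Borel--Cantelli lemma gives (\ref{stab}). The constants were chosen in the order $\alpha$, $C_1$, $B$, $m_0$, $\ep$. \done

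\end{document}
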